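# MANY DOMINATING REALS: LOCALISATION, THE LAVER PROPERTY AND THE BOREL CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, under CH, for every regular $\kappa\ge\aleph_2$ there is a proper $\aleph_2$-cc poset with the Laver property that forces the Borel conjecture together with $\mathfrak b=\mathfrak d=\kappa$. The continuum can be any $\mu=\mu^{\aleph_0}\ge\kappa$. In these models, all localisation cardinals with ground model parameters equal $\aleph_1$. Those with new parameters, as well as the covering numbers of Yorioka ideals, can take continuum many values.

## 1. Introduction

Cardona, Klausner and Mejía [CKM21] forced continuum many different localisation cardinals, anti-localisation cardinals, and uniformity and covering numbers of Yorioka ideals. Their poset enlarges the continuum without adding Cohen or random reals, but it keeps $\mathfrak d=\aleph_1$. We develop a construction which also avoids Cohen and random reals, and which makes $\mathfrak b$ as large as desired.

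**Notation 1.1.**

(1) A *width* is a function $h\colon\omega\to\omega\smallsetminus\{0\}$ tending to infinity.

(2) For a sequence $b$ of non-empty finite sets, $\prod b:=\prod_n b(n)$ and $\mathcal S(b,h):=\prod_n[b(n)]^{\le h(n)}$. Members of $\mathcal S(b,h)$ are *slaloms*. We write $x\in\varphi$, $x\in^*\varphi$ or $x\in^\infty\varphi$ if $x(n)\in\varphi(n)$ holds for all, almost all or infinitely many $n$, respectively. "Almost all" always means "all but finitely many".

(3) For $\sigma\in(2^{<\omega})^\omega$, $[\sigma]_\infty$ is the set of $x\in2^\omega$ that extend $\sigma(n)$ for infinitely many $n$.

**Definition 1.2.**

(1) $\mathfrak c^\forall_{b,h}$ is the least number of slaloms in $\mathcal S(b,h)$ needed to catch every member of $\prod b$ in the sense of $\in^*$. Dually, $\mathfrak v^\forall_{b,h}$ is the least size of a subset of $\prod b$ not caught by a single slalom. Using $\in^\infty$ instead gives $\mathfrak c^\exists_{b,h}$ and $\mathfrak v^\exists_{b,h}$.

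(2) For increasing $f$, the *Yorioka ideal* $\mathcal I_f$ [Yor02] consists of the subsets of those $[\sigma]_\infty$ for which $\forall j\,\forall^\infty n\colon|\sigma(n)|\ge f(n^j)$.

(3) A set $X\subseteq 2^\omega$ has *strong measure zero* iff it belongs to every $\mathcal I_f$. The *Borel conjecture* says that all such sets are countable.

(4) An extension $N'$ of $N$ has the *Laver property* if, for all $b$ and all widths $h$ in $N$, every $x\in\prod b$ in $N'$ satisfies $x\in\varphi$ for some $\varphi\in\mathcal S(b,h)\cap N$.

The Laver property excludes Cohen and random reals. Our goal is the following result.

**Main Theorem.** *Assume* CH *and let $\kappa\ge\aleph_2$ be regular. Then there is a proper $\aleph_2$-cc poset with the Laver property forcing the Borel conjecture and $\mathfrak b=\mathfrak d=\kappa$.*

**Motivation.** Goldstern and Shelah [GS93] presented their work on localisation cardinals as part of a search for consistency techniques with a large continuum. The product and creature constructions that followed [Kel08, KS12, FGKS17, GK21, KM22, CKM21] are all $\omega^\omega$-bounding.

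The usual ways of adding many dominating reals do not combine with the Laver property. Finite support iterations add Cohen reals, and so does the product of two Laver or Mathias posets. Brendle's shattered iterations [Bre23] add both Cohen and random reals. Countable support iterations preserve the Laver property, but they only reach $\mathfrak c=\aleph_2$.

The same limitation affects the Borel conjecture. It implies $\mathfrak b\ge\aleph_2$, by Rothberger [Rot41]. Laver [Lav76] proved it consistent with $\mathfrak c=\aleph_2$, and it also holds in the Mathias model (see [Bau83]). Judah, Shelah and Woodin [JSW90] obtained it with a large continuum by adding random reals afterwards, which leaves $\mathfrak b=\mathfrak d=\aleph_2$. We know of no earlier model of the Borel conjecture with $\mathfrak d>\aleph_2$, and of no earlier extension of a model of CH with the Laver property and $\mathfrak d>\aleph_2$. By the Main Theorem, Rothberger's bound is the only restriction that the Borel conjecture places on the value of $\mathfrak b$.

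**Method.** We iterate Mathias forcing relative to an increasing chain of selective ultrafilters. Such chains go back to Blass and Shelah [BS89]. A condition has countably many stems, listed in the ground model. An extension may add countably many new stems, but it may lengthen only finitely many old ones. These supports are modelled on Fuchino, Shelah and Soukup [FSS97]. Pure decision is proved as for Magidor's iteration of Prikry forcing (see [Git10]), and the proof of the Laver property adapts Shelah's preservation argument (see [BJ95, Section 6.3]).

The main difficulty is to keep the iteration going. After $\omega_2$ steps we have $\operatorname{cov}(\mathcal M)=\aleph_1<\mathfrak c$, so the standard construction of a selective ultrafilter is no longer available. Instead, we generate the next ultrafilter by $\aleph_1$ sets. Each is obtained by applying a ground model rule to a single real, the *clock*, which is normally just the latest Mathias real. This is in the spirit of Brendle's theorem [Bre95] that one Mathias real makes $\mathfrak d=\aleph_1$.

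These few sets must decide all reals added so far, including reals that cannot be computed from the clock. We show that the iteration behaves like a Markov process with finitely many possible states for each reading of the clock. An idempotent argument then provides a rule that works for all these states at once.

Here is the precise form of the Main Theorem.

**Theorem 1.3.** *Assume* CH. *Let $\kappa\ge\aleph_2$ be regular and let $\mu=\mu^{\aleph_0}\ge\kappa$. Then there is a proper $\aleph_2$-cc poset with the Laver property forcing:*

*(I) $\mathfrak b=\mathfrak d=\mathfrak s=\mathfrak u=\kappa$ and $\mathfrak c=\mu$;*

*(II) the Borel conjecture;*

*(III) $\operatorname{cov}(\mathcal M)=\operatorname{cov}(\mathcal N)=\aleph_1$, and $\mathfrak v^\forall_{b,h}=\mathfrak c^\forall_{b,h}=\aleph_1$ for all $b$ and all widths $h$ in the ground model with $h(n)<|b(n)|$ for all $n$;*

*(IV) for each infinite $\lambda\le\mu$ with $\lambda^{\aleph_0}=\lambda$ in the ground model, there is an increasing $f$ such that, for $b(n):=2^{f(n)}$ and $h(n):=n+1$,*
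$$\mathfrak c^\forall_{b,h}=\mathfrak c^\exists_{b,h}=\operatorname{cov}(\mathcal I_f)=\lambda .$$

**Structure of the paper.**

- Section 2: We review Mathias forcing and prove the two combinatorial lemmas behind the new ultrafilters.
- Section 3: We prepare the ground model and fix the supports.
- Section 4: We define the countable pieces of the forcing and show that they cohere.
- Section 5: We construct the selective ultrafilters.
- Section 6: We prove the Laver property.
- Section 7: We assemble the pieces and prove Theorem 1.3.
- Section 8: We list some open problems.

## 2. Ultrafilters and Schedules

### 2.1. Mathias forcing

A non-principal ultrafilter $U$ on $\omega$ is *selective* if, for any sets $Y_i\in U$ ($i<\omega$), there is a $Y\in U$ with $Y\smallsetminus(i+1)\subseteq Y_i$ for all $i\in Y$.

The poset $\mathbb M(U)$ consists of the pairs $(u,X)\in[\omega]^{<\omega}\times U$. We let $(v,Y)\le(u,X)$ if $u$ is an initial segment of $v$ and $(v\smallsetminus u)\cup Y\subseteq X$.

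**Fact 2.1** (see [Mat77]). *Let $U$ be selective in a model $N$.*

*(a) Given $(u,X)$ and a sentence of the forcing language, some $(u,Y)\le(u,X)$ decides it.*

*(b) In any extension of $N$, an infinite $a\subseteq\omega$ is $\mathbb M(U)$-generic over $N$ iff $a\subseteq^*X$ for all $X\in U$. In this case the enumeration of $a$ dominates $N$.*

*(c) If $a$ is generic and $\langle Y_v\mid v\in[\omega]^{<\omega}\rangle\in N$ consists of members of $U$, then $a\smallsetminus v\subseteq Y_v$ for almost all initial segments $v$ of $a$.*

*(d) If $\dot x$ is a name for a member of $\prod b$ and $h$ is a width, then for every $u$ there are $Y\in U$ and $\varphi\in\mathcal S(b,h)$ with $(u,Y)\Vdash\dot x\in\varphi$.*

For completeness, we recall the argument for (d). Choose $0=m_0<m_1<\cdots$ such that $h(n)\ge2^k$ for $n\ge m_k$. By (a) and selectivity, there is a set $Y=\{y_0<y_1<\cdots\}\in U$ above $u$ such that $(u\cup v,Y\smallsetminus y_k)$ decides $\dot x{\restriction}m_{k+1}$ for all $v\subseteq\{y_0,\dots,y_{k-1}\}$. This leaves at most $2^k$ values for $\dot x(n)$ when $m_k\le n<m_{k+1}$.

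### 2.2. Schedules

**Definition 2.2.** A *schedule* is a set $y\subseteq\omega^{<\omega}\smallsetminus\{\varnothing\}$ containing infinitely many initial segments of every $r\in\omega^\omega$. Put
$$y[r]:=\{r(k)\mid r{\restriction}(k+1)\in y\}.$$
Let $\mathbb Y$ be the set of schedules, where $y'\le y$ iff every $r\in\omega^\omega$ has only finitely many initial segments in $y'\smallsetminus y$.

Both notions are $\Pi^1_1$, hence absolute. Note that $y'\le y$ implies $y'[r]\subseteq^*y[r]$.

The preorder $\mathbb Y$ is $\sigma$-closed. Indeed, given $y_0\ge y_1\ge\cdots$, define a lower bound $y$ by recursion: if $o$ has exactly $n$ proper initial segments in $y$, let $o\in y$ iff $o\in y_0\cap\dots\cap y_n$.

Fix a schedule $y$. A *rule in $y$* is a family $\bar B=\langle B_o\mid o\in\omega^{<\omega}\rangle$ such that $B_o\subseteq y$ consists of proper extensions of $o$, and every $r\in\omega^\omega$ extending $o$ has exactly one initial segment in $B_o$. For example, $B_o$ could consist of the minimal proper extensions of $o$ in $y$. A rule *generates* a schedule $y'\subseteq y$, namely the least set that includes $B_\varnothing$ and includes $B_o$ whenever it contains $o$.

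**Definition 2.3.** A *process* consists of a countable set $\Sigma$, a finite-to-one map $\pi\colon\Sigma\to\omega$, and an ultrafilter $W_\sigma$ on $\Sigma$ for each word $\sigma\in H:=\Sigma^{<\omega}$. We apply $\pi$ to words letter by letter.

(1) A *guide* is a family $\bar Z=\langle Z_\sigma\mid\sigma\in H\rangle$ with $Z_\sigma\in W_\sigma$.

(2) A sequence $z\in\Sigma^\omega$ *follows* $\bar Z$ if $z(k)\in Z_{z\restriction k}$ for almost all $k$.

(3) A number $k$ is a *$y$-stop* of $z$ if $\pi(z{\restriction}k)\in y$.

Thus a schedule only sees the image of $z$ under $\pi$. In the next two lemmas a process is fixed, and $z$ may belong to any generic extension. The first proof builds on the Galvin–Glazer proof of Hindman's theorem (see [HS12]).

**Lemma 2.4.** *For every $c\colon H\to2$ and $y\in\mathbb Y$ there are $y'\le y$ and a guide $\bar Z$ such that, whenever $z$ follows $\bar Z$, the value $c(z{\restriction}k)$ is the same for almost all $y'$-stops $k$ of $z$.*

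*Proof.* Let $\bar B$ be a rule in $y$. For $o\in\omega^{<\omega}$, let $H_o$ be the set of words $\tau$ such that $\pi(\tau)$ extends $o$ and has no proper initial segment in $B_o$. There is no infinite chain in $H_o$, so we can define ultrafilters $\nu^o_\tau$ on $H$, for $\tau\in H_o$, by well-founded recursion. If $\pi(\tau)\in B_o$, then $\nu_\tau^o$ is principal at $\tau$. Otherwise,
$$E\in\nu^o_\tau\iff\{\ell\in\Sigma\mid E\in\nu^o_{\tau^\frown\ell}\}\in W_\tau .$$
Define a Boolean endomorphism of $\mathcal P(H)$ by
$$\Phi_{\bar B}(E):=\{\sigma\in H\mid E\in\nu^{\pi(\sigma)}_\sigma\}.$$
Whether $\sigma\in\Phi_{\bar B}(E)$ depends only on the component $B_{\pi(\sigma)}$ of the rule. By induction on $H_o$, we have $\Phi_{\bar B}\circ\Phi_{\bar B'}=\Phi_{\bar B''}$, where $B''_o:=\bigcup_{o'\in B_o}B'_{o'}$.

The Boolean endomorphisms of $\mathcal P(H)$ form a closed subset of $2^{\mathcal P(H)\times H}$. For fixed $\Psi$, the map $\Phi\mapsto\Phi\circ\Psi$ is continuous. Let $K$ be the closure of the set of all $\Phi_{\bar B}$. We claim:

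$(*_1)$ For $\Psi\in K$ and finite $\mathcal E\subseteq\mathcal P(H)$, there is a rule $\bar B'$ with $\Phi_{\bar B'}(E)=\Psi(E)$ for all $E\in\mathcal E$.

Indeed, for each $o$, only finitely many $\sigma$ satisfy $\pi(\sigma)=o$. So some rule agrees with $\Psi$ on all pairs $(E,\sigma)$ with $E\in\mathcal E$ and $\pi(\sigma)=o$. Take the $o$-th component of that rule as $B'_o$.

By $(*_1)$, each $\Phi_{\bar B}\circ\Psi$ with $\Psi\in K$ is a limit of maps $\Phi_{\bar B}\circ\Phi_{\bar B'}$, so it belongs to $K$. By continuity, $K$ is closed under composition. The Ellis–Numakura lemma now yields a $\Phi\in K$ with $\Phi\circ\Phi=\Phi$.

For $d<2$, let $C_d:=c^{-1}[\{d\}]$, $G_d:=\Phi(C_d)$ and $E_d:=C_d\cap G_d$. Then $G_0,G_1$ partition $H$, and $\Phi(E_d)=G_d$. By $(*_1)$, fix a rule $\bar B$ with $\Phi_{\bar B}(E_d)=G_d$ for both $d$, and let $y'$ be the schedule it generates.

Given $\tau\in H$, let $\sigma$ be the longest initial segment of $\tau$ with $o:=\pi(\sigma)\in y'\cup\{\varnothing\}$. Let $d$ be such that $\sigma\in G_d$, and put
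$$Z_\tau:=\{\ell\mid E_d\in\nu^o_{\tau^\frown\ell}\iff E_d\in\nu^o_\tau\}\in W_\tau .$$

Suppose that $z$ follows $\bar Z$ from a $y'$-stop $k$ onwards, and that $z{\restriction}k\in G_d$. Let $o:=\pi(z{\restriction}k)$ and let $k'$ be the next stop. Then $E_d\in\nu^o_{z\restriction j}$ for $j=k$, and hence for all $j\in[k,k']$. So $z{\restriction}k'\in E_d\subseteq G_d$. By induction, all later stops have colour $d$. □

**Lemma 2.5.** *Let $D_k\subseteq H$ for $k<\omega$, and let $y\in\mathbb Y$. There are $y'\le y$ and a guide $\bar Z$ with the following property. Suppose that $z$ follows $\bar Z$ and has infinitely many initial segments in each $D_k$. Then, for almost all pairs $k<k'$ of consecutive $y'$-stops, there is a $j\in[k,k']$ with $z{\restriction}j\in D_k$.*

*Proof.* Define ranks as usual. Let $\rho_k(\sigma)=0$ iff $\sigma\in D_k$. For other $\sigma$, let $\rho_k(\sigma)$ be the least $\xi$ with $\{\ell\mid\rho_k(\sigma^\frown\ell)<\xi\}\in W_\sigma$, or $\infty$ if there is none. Choose $Z_\sigma\in W_\sigma$ such that, for all $k\le|\sigma|$ and $\ell\in Z_\sigma$:

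- if $0<\rho_k(\sigma)<\infty$, then $\rho_k(\sigma^\frown\ell)<\rho_k(\sigma)$;
- if $\rho_k(\sigma)=\infty$, then $\rho_k(\sigma^\frown\ell)=\infty$.

Call a word $\sigma$ of length $\ge k$ *$k$-unfinished* if $\sigma(j)\in Z_{\sigma\restriction j}$ for $k\le j<|\sigma|$, and $0<\rho_k(\sigma{\restriction}j)<\infty$ for $k\le j\le|\sigma|$. There is no infinite chain of such words. As $\pi$ is finite-to-one, König's lemma shows that each $r\in\omega^\omega$ extends $\pi(\sigma)$ for only finitely many $k$-unfinished $\sigma$.

Let $B_o$ consist of the minimal proper extensions of $o$ that lie in $y$ and are not the image of an $|o|$-unfinished word. This is a rule. Let $y'$ be the schedule it generates.

Let $z$ be as in the statement, following $\bar Z$ from the stop $k$ onwards, and let $k'$ be the next stop. Since $z$ keeps returning to $D_k$, we have $\rho_k(z{\restriction}j)<\infty$ for all $j\ge k$. But $z{\restriction}k'$ is not $k$-unfinished, so $\rho_k(z{\restriction}j)=0$ for some $j\in[k,k']$. □

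## 3. The Frame of the Forcing

Assume CH and fix $\kappa,\mu$ as in Theorem 1.3. The index set is the ordinal sum $\eta:=\mu+\kappa$, which has size $\mu$ and cofinality $\kappa$.

A *ladder system* assigns to each $\delta<\eta$ of cofinality $\omega$ a cofinal set $C_\delta\subseteq\delta$ of order type $\omega$. A *limit point* of $S\subseteq\eta$ is a limit ordinal $\delta$ with $\sup(S\cap\delta)=\delta$. It need not belong to $S$.

**Definition 3.1.** Given a ladder system, $S\subseteq\eta$ is *closed* if it is countable and $C_\delta\subseteq S$ for every limit point $\delta$ of $S$. Let $\operatorname{top}(S):=\sup\{\alpha+1\mid\alpha\in S\}$.

Finite sets, finite unions of closed sets, and initial segments of closed sets are closed.

**Lemma 3.2.** *There is a $\sigma$-closed $\aleph_2$-cc poset forcing:*

*(A) for any $\mu$ many dense subsets of $\mathbb Y$, some filter on $\mathbb Y$ meets all of them;*

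*(B) there is a ladder system for which every countable subset of $\eta$ is contained in a closed set.*

*Proof.* Force with the countable partial functions from $\mu^+$ to $\omega$. This poset is $\aleph_2$-cc by CH, and it does not change $\mathbb Y$.

(A): Since $|\mathbb Y|=\aleph_1$, the dense sets appear in the extension by a bounded set of coordinates. The next $\omega_1$ coordinates code a function $F\colon\omega_1\to\mathbb Y$ that is generic for countable partial functions. Let $y_\xi:=F(\xi)$ if this is a lower bound of $\langle y_\zeta\mid\zeta<\xi\rangle$. Otherwise, let $y_\xi$ be the first lower bound in a fixed ground model well-order. By density, this decreasing sequence meets all the given sets.

(B): Fix a ladder system $\langle C'_\delta\rangle$ in the ground model. Call a countable $S$ *almost closed* if $C'_\delta\subseteq^*S$ for all limit points $\delta$ of $S$. We show by induction on $\beta\le\eta$ that each countable $X\subseteq\beta$ is contained in an almost closed subset of $\beta$.

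Only the case $\operatorname{cf}(\beta)=\omega$ needs an argument. Let $\langle\beta_n\rangle$ enumerate $C'_\beta$ and take almost closed sets $S_n\subseteq\beta_n$ containing $X\cap\beta_n$. Then
$$C'_\beta\cup S_0\cup\bigcup_n(S_{n+1}\smallsetminus\beta_n)$$
is as required.

Let $m$ be the generic function, and obtain $C_\delta$ by deleting the first $m(\delta)$ elements of $C'_\delta$. Given a condition $m_0$ and a countable $X$, take an almost closed $S$ that includes $X$ and each $C'_\delta$ with $\delta\in\operatorname{dom}m_0$. As $S$ has countably many limit points, some extension of $m_0$ forces that $S$ is closed. □

This poset adds no countable sequences of ordinals. From now on, $V$ denotes the resulting extension, so CH, (A) and (B) hold in $V$. We fix a ladder system as in (B) and write $C_\delta=\{\delta_0<\delta_1<\cdots\}$. Closed sets are always taken from $V$.

## 4. The Forcing Construction

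### 4.1. The countable pieces

**Notation 4.1.** Let $S$ be closed and $\mathbb X:=[\omega]^\omega$.

(1) A *stem on $S$* is a function $s\colon S\to[\omega]^{<\omega}$.

(2) For stems on $S$, $t\sqsupseteq s$ means that $s(\beta)$ is an initial segment of $t(\beta)$ for all $\beta$, and $s(\beta)=t(\beta)$ for almost all $\beta$.

(3) For any object indexed by $S$, "${\restriction}\gamma$" denotes restriction to $S\cap\gamma$.

For each stem $s$ on a closed set $S$, we define a poset $\mathbb P_s$ adding a sequence $a=\langle a_\beta\mid\beta\in S\rangle\in\mathbb X^S$, and a filter $U_S$ in $V[a]$. The definition is by recursion on $\delta:=\operatorname{top}(S)$. At stage $\delta>0$ we also choose a single filter $\mathcal F_\delta\in V$ on $\mathbb Y$, which serves all $S$ with this top. It is chosen in Theorem 5.3, where we show that $U_S$ is a selective ultrafilter.

*All results of Sections 4 and 5 are proved by simultaneous induction on $\delta$.* So we may use any of them for closed sets with smaller top, such as $S\cap\beta$ for $\beta\in S$. For $S=\varnothing$, the poset is trivial and $U_\varnothing$ is a fixed selective ultrafilter in $V$.

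**Definition 4.2.** A *constraint at $\beta\in S$ for $s$* is a Borel function $A\colon\mathbb X^{S\cap\beta}\to\mathcal P(\omega)$ such that $\mathbb P_{s\restriction\beta}$ forces $A(\dot a)\in U_{S\cap\beta}$.

**Conditions.** A *condition* $p$ consists of a closed set $S_p$, a stem $s_p$ on $S_p$, and a constraint $A^p_\beta$ for $s_p$ at each $\beta\in S_p$. The poset $\mathbb P_s$ consists of the conditions with $S_p=S$ and $s_p\sqsupseteq s$.

**Order.** In $\mathbb P_s$, $q\le p$ iff $s_q\sqsupseteq s_p$ and, for all $\beta\in S$,
$$q{\restriction}\beta\Vdash(s_q(\beta),A^q_\beta(\dot a))\le(s_p(\beta),A^p_\beta(\dot a))\text{ in }\mathbb M(U_{S\cap\beta}).$$

Let $\mathbf 1_s$ be the condition with stem $s$ whose constraints are constantly $\omega$. For $t\sqsupseteq s$, $\mathbb P_t$ is the part of $\mathbb P_s$ below $\mathbf 1_t$. A generic filter $G$ defines $a_\beta:=\bigcup_{p\in G}s_p(\beta)$.

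A sequence $a\in\mathbb X^S$ *obeys $p$ at $\beta$* if $s_p(\beta)$ is an initial segment of $a_\beta$ and $a_\beta\smallsetminus s_p(\beta)\subseteq A^p_\beta(a{\restriction}\beta)$. Let $[p]$ be the Borel set of sequences that obey $p$ everywhere.

**Definition 4.3.** The *clock* of $a\in\mathbb X^S$ is the following $r\in\omega^\omega$.

- If $\delta=\beta+1$, then $r$ is the increasing enumeration of $a_\beta$.
- If $\delta$ is a limit, then $r(n)$ is the least element of $a_{\delta_n}$ above the $n$-th element of $a_{\delta_0}$.

In both cases $r(n)\ge n$. Let $U_S$ be the filter generated in $V[a]$ by the cofinite sets and the sets $y[r]$ for $y\in\mathcal F_\delta$.

This is a proper filter containing $\operatorname{ran}r$. Note that $\mathbb P_s$ depends only on the $\mathcal F_\gamma$ with $\gamma<\delta$.

### 4.2. Basic properties

**Fact 4.4.**

*(a) Finitely many conditions with the same stem have a meet, obtained by intersecting their constraints. Hence $\mathbb P_s$ is $\sigma$-centred.*

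*(b) The map $p\mapsto p{\restriction}\gamma$ is a projection onto $\mathbb P_{s\restriction\gamma}$. If $s_p,s_q$ agree on $S\smallsetminus\gamma$ and $p{\restriction}\gamma$, $q{\restriction}\gamma$ are compatible, then so are $p,q$.*

*(c) If $G$ is generic, then $a\in\mathbb X^S$ and $G=\{p\mid a\in[p]\}$. Every name for a real is equivalent to a Borel function of $\dot a$.*

*(d) If $\beta=\max S$, then $\mathbb P_s$ is dense in the part of $\mathbb P_{s\restriction\beta}*\mathbb M(U_{S\cap\beta})$ below $(s(\beta),\omega)$.*

*(e) If $p$ has stem $s$, then every generic $a$ obeys $p$ at almost all $\beta\in S$.*

*Proof.* For (a), note that there are only countably many $t\sqsupseteq s$. For (b), an extension of $p{\restriction}\gamma$ can be continued by the rest of $p$, and constraints over equal stems can be intersected.

For (c), a stem at $\beta$ can be lengthened after extending the condition below $\beta$ to decide a large element of the constraint. So $a\in\mathbb X^S$. Clearly $p\in G$ implies $a\in[p]$.

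Conversely, suppose that $q$ forces $\dot a\in[p]$. After lengthening finitely many stems, $s_q\sqsupseteq s_p$. Then $q{\restriction}\beta$ forces $s_q(\beta)\smallsetminus s_p(\beta)\subseteq A^p_\beta(\dot a)$ for each $\beta$. Intersecting the constraints of $q$ with those of $p$ thus gives a common extension. The claim about names follows by the ccc, and it yields (d).

For (e), given $q$, intersect $A^q_\beta$ with $A^p_\beta$ at every $\beta$ where $s_q(\beta)=s(\beta)$. □

For an ordinal $\gamma$, the *quotient* in $V[a{\restriction}\gamma]$ is the $\sigma$-centred poset $\{p\in\mathbb P_s\mid a{\restriction}\gamma\in[p{\restriction}\gamma]\}$.

A *$\gamma$-tail* is a condition with stem $s$ whose constraints below $\gamma$ are constantly $\omega$. All $\gamma$-tails belong to the quotient, and they are closed under finite meets. We regard $\mathbb P_{s\restriction\gamma}$ as a subset of $\mathbb P_s$ by padding with $\mathbf 1_s$.

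**Observation 4.5.**

(a) If $p$ is in the quotient and $s_p$ agrees with $s$ on $S\smallsetminus\gamma$, then $p$ is equivalent in the quotient to a $\gamma$-tail. Use the constraints of $p$ when $a{\restriction}\gamma\in[p{\restriction}\gamma]$, and $\omega$ otherwise.

(b) (*Mixing.*) Every $\mathbb P_{s\restriction\gamma}$-name for a $\gamma$-tail is forced to be equivalent to one fixed $\gamma$-tail. Define its constraints by cases along a countable maximal antichain that decides the name.

(c) If $\gamma_0<\gamma_1<\cdots$ is cofinal in $\delta$ and $w_n$ is a $\gamma_n$-tail, then the meet $\bigwedge_nw_n$ exists, since only finitely many $w_n$ matter at each coordinate.

**Lemma 4.6** (pure decision). *Let $\psi$ be a sentence of the forcing language of $\mathbb P_s$ and let $\gamma$ be an ordinal. In $V[a{\restriction}\gamma]$, some $\gamma$-tail decides $\psi$ in the quotient.*

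*Proof.* We may assume $\gamma<\delta$. Suppose that $\delta=\beta+1$. By Fact 2.1(a) and mixing, there is a $\beta$-tail that is forced to decide $\psi$ over $V[a{\restriction}\beta]$. Apply the induction hypothesis to the sentence saying that this decision is positive, and take the meet.

Now let $\delta$ be a limit, and fix a cofinal sequence $\gamma=\gamma_0<\gamma_1<\cdots$. Let $\chi_n$ say that, in $V[a{\restriction}\gamma_n]$, no $\gamma_n$-tail decides $\psi$.

By induction, some $\gamma_n$-tail of $\mathbb P_{s\restriction\gamma_{n+1}}$ decides among three alternatives: $\chi_{n+1}$ holds, some $\gamma_{n+1}$-tail forces $\psi$, or some $\gamma_{n+1}$-tail forces $\neg\psi$. In the last two cases, mixing gives a $\gamma_n$-tail deciding $\psi$. So, by mixing again, there is a $\gamma_n$-tail $w_n$ forcing $\chi_n\Rightarrow\chi_{n+1}$.

If $\chi_0$ holds, then $\bigwedge_nw_n$ forces every $\chi_n$. Take an extension $q$ in the quotient that decides $\psi$, and an $n$ such that $s_q$ agrees with $s$ on $S\smallsetminus\gamma_n$. By Observation 4.5(a), $q$ forces $\neg\chi_n$, a contradiction. □

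**Lemma 4.7.** *Let $a$ be $\mathbb P_s$-generic, with clock $r$.*

*(a) If $\delta$ is a limit, then $r(n)=i_n:=\min(a_{\delta_n}\smallsetminus s(\delta_n))$ for almost all $n$.*

*(b) The clock is eventually strictly increasing.*

*(c) If $\beta\in S$ and $X\in U_{S\cap\beta}$, then $\operatorname{ran}r\subseteq^*X$. Hence $U_{S\cap\beta}\subseteq U_S$.*

*Proof.* By induction, the $U_{S\cap\beta}$ for $\beta\in S$ form an increasing chain. So the successor case follows from Fact 2.1(b).

Let $\delta$ be a limit. Apply Fact 4.4(e) to suitable constraints at the $\delta_n$. We find that, for almost all $n$, the number $i_n$ lies in $X$, exceeds $i_{n-1}$, and exceeds the $n$-th element of $a_{\delta_0}$. Since $a_{\delta_0}$ dominates $V$, its $n$-th element is above $s(\delta_n)$ for almost all $n$. All three claims follow. □

The next lemma shows that the pieces fit together.

**Lemma 4.8** (restriction). *Let $S\subseteq S'$ be closed, let $s'$ be a stem on $S'$, and let $s:=s'{\restriction}S$. If $a$ is $\mathbb P_{s'}$-generic, then $a{\restriction}S$ is $\mathbb P_s$-generic and $U_S\subseteq U_{S'}$.*

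*Proof.* Here the induction is on $\delta=\operatorname{top}(S')$. If $\operatorname{top}(S)<\delta$, then $S\subseteq S'\cap\beta$ for some $\beta\in S'$, and we use the induction hypothesis and Lemma 4.7(c).

Suppose that $\operatorname{top}(S)=\delta>0$. The two filters have the same generators, so only genericity needs proof. If $\delta=\beta+1$, then $a_\beta$ is almost contained in every member of $U_{S\cap\beta}\subseteq U_{S'\cap\beta}$, and Facts 2.1(b) and 4.4(d) apply.

Let $\delta$ be a limit. For $p\in\mathbb P_s$, let $p^+$ be obtained by padding $p$ with $\mathbf 1_{s'}$ on $S'\smallsetminus S$. This is a condition, by the induction hypothesis. Also by the induction hypothesis and Fact 4.4(b), the set $\{p\in\mathbb P_s\mid a{\restriction}S\in[p]\}$ is upward closed and its members are pairwise compatible. It thus suffices to show:

$(*_2)$ For every $q\in\mathbb P_{s'}$ and every dense $D\subseteq\mathbb P_s$, there is a $p\in D$ such that $p^+$ is compatible with $q$.

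Fix $m$ such that $s_q$ agrees with $s'$ on $S'\smallsetminus\delta_m$. For $n\ge m$, let $\theta_n$ be the following sentence of the forcing language of $\mathbb P_{s\restriction\delta_n}$:

"for every $u$ in the generic filter, $u^+$ is compatible with $q{\restriction}\delta_n$".

By the induction hypothesis, $q{\restriction}\delta_n$ forces that $\dot a{\restriction}(S\cap\delta_n)$ is a generic sequence satisfying $\theta_n$. In particular, some $u_0\in\mathbb P_{s\restriction\delta_m}$ forces $\theta_m$.

Consider a $\mathbb P_{s\restriction\delta_n}$-extension in which $\theta_n$ holds. By Lemma 4.6, some $\delta_n$-tail $w$ of $\mathbb P_{s\restriction\delta_{n+1}}$ decides $\theta_{n+1}$. Suppose the decision is negative. Then $u\wedge w$ forces $\neg\theta_{n+1}$ for some $u$ in the generic filter. By $\theta_n$ and Fact 4.4(b), $(u\wedge w)^+$ is compatible with $q{\restriction}\delta_{n+1}$. This contradicts the previous paragraph.

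By mixing, there is therefore a $\delta_n$-tail $w_n$ forcing $\theta_n\Rightarrow\theta_{n+1}$. Choose $p\in D$ below $u_0\wedge\bigwedge_{n\ge m}w_n$. Take $n\ge m$ such that $s_p$ agrees with $s$ on $S\smallsetminus\delta_n$. As $p$ forces $\theta_n$, the conditions $p^+{\restriction}\delta_n$ and $q{\restriction}\delta_n$ are compatible. By Fact 4.4(b), so are $p^+$ and $q$. □

## 5. Clocks and Selective Ultrafilters

Fix a stem $s$ on a closed set $S\ne\varnothing$, and an injection $e\colon S\to\omega$.

For $i<\omega$, let $T_i$ be the set of all $t\sqsupseteq s$ such that $t(\beta)\smallsetminus s(\beta)\subseteq i+1$ for all $\beta$, and $t(\beta)=s(\beta)$ whenever $e(\beta)>i$. This set is finite. The *state of $a$ at time $i$* is the stem $t_i\in T_i$ given by
$$t_i(\beta):=s(\beta)\cup(a_\beta\cap(i+1))\quad\text{for }e(\beta)\le i .$$

At almost every tick of the clock, the generic satisfies whichever condition was assigned in advance to its current state.

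**Lemma 5.1** (renewal). *In $V$, let $p_{i,t}$ be a condition with stem $t$, for each $i<\omega$ and $t\in T_i$. If $a$ is $\mathbb P_s$-generic with clock $r$, then $a\in[p_{i,t_i}]$ for almost all $i\in\operatorname{ran}r$.*

*Proof.* Fix $\gamma\in S$ and work in $V[a{\restriction}\gamma]$. Let $T'_i:=\{t\in T_i\mid t{\restriction}\gamma=t_i{\restriction}\gamma\}$, and put
$$X:=\{i\mid\forall t\in T'_i\colon a{\restriction}\gamma\in[p_{i,t}{\restriction}\gamma]\},\qquad Y_i:=\bigcap_{t\in T'_i}A^{p_{i,t}}_\gamma(a{\restriction}\gamma).$$
Each $Y_i$ is in $U_{S\cap\gamma}$, since $a{\restriction}\gamma$ extends the stem $t_i{\restriction}\gamma$.

We also have $X\in U_{S\cap\gamma}$. This is trivial if $S\cap\gamma=\varnothing$. Otherwise, apply the induction hypothesis to the finite meets $\bigwedge\{p_{i,t}{\restriction}\gamma\mid t\in T_i,\ t{\restriction}\gamma=t'\}$. It shows that $X$ contains almost all values of the clock of $a{\restriction}\gamma$.

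By selectivity, there is a $Z_\gamma\in U_{S\cap\gamma}$ such that $Z_\gamma\subseteq X\smallsetminus e(\gamma)$, and $Z_\gamma\smallsetminus(i+1)\subseteq Y_i$ for all $i\in Z_\gamma$. By choosing a name, we regard $Z_\gamma$ as a constraint at $\gamma$ for $s$.

Let $t_i^\gamma\in T_i$ agree with $t_i$ on $S\cap(\gamma+1)$ and with $s$ elsewhere. By construction:

$(*_3)$ If $i\in a_\gamma\smallsetminus s(\gamma)$ and $a_\gamma\smallsetminus i\subseteq Z_\gamma$, then $a$ obeys $p_{i,t_i^\gamma}$ at all coordinates $\le\gamma$.

If $\delta=\gamma+1$, then $a_\gamma\subseteq^*Z_\gamma$, and we are done.

Let $\delta$ be a limit and let $i_n$ be as in Lemma 4.7. Let $p_n$ be $p_{i,t}$ for $i=i_n$ and $t=t^{\delta_n}_{i_n}$. Both $i_n$ and $p_n$ are determined by $a{\restriction}(\delta_n+1)$, and $a$ extends the stem of $p_n$. Hence the finite intersection
$$Z_\beta\cap\bigcap_{n\colon\delta_n<\beta}\big(A^{p_n}_\beta(a{\restriction}\beta)\smallsetminus(i_n+1)\big)$$
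defines a constraint at $\beta$ for $s$.

By Fact 4.4(e), for all large $n$, the sequence $a$ obeys these constraints at every $\beta\ge\delta_n$. Fix such an $n$. For $\beta>\delta_n$, the set $a_\beta\smallsetminus s(\beta)$ lies above $i_n$, so $t_{i_n}=t_{i_n}^{\delta_n}$. Moreover, $a$ obeys $p_n$ above $\delta_n$ by the choice of the constraints, and elsewhere by $(*_3)$. Lemma 4.7(a) completes the proof. □

For $t\sqsupseteq s$, write $t\Vdash^*\psi$ if some condition with stem $t$ forces $\psi$. By Lemma 4.6 for $\mathbb P_t$ and Fact 4.4(a), exactly one of $t\Vdash^*\psi$ and $t\Vdash^*\neg\psi$ holds, and $\Vdash^*$ respects finite conjunctions.

We can now define a process in $V$. Let
$$\Sigma:=\{(i,t)\mid i<\omega,\ t\in T_i\},\qquad\pi(i,t):=i .$$
Let $\dot z$ name the sequence $z(k):=(r(k),t_{r(k)})$, whose image under $\pi$ is the clock. For a word $\sigma$ with last letter $(i,t)$, let
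$$W_\sigma:=\{Z\subseteq\Sigma\mid t\Vdash^*\dot z(|\sigma|)\in Z\}.$$
This is an ultrafilter. The ultrafilter for the empty word is arbitrary.

**Corollary 5.2.** *$\mathbb P_s$ forces the following.*

*(a) Suppose that, in $V$, a finite set of sentences is assigned to each letter of $\Sigma$. Then for almost all $k$, writing $z(k)=(i,t)$, each sentence $\psi$ assigned to $z(k)$ is true iff $t\Vdash^*\psi$.*

*(b) The sequence $z$ follows every guide from $V$.*

*Proof.* For (a), apply Lemma 5.1 to conditions $p_{i,t}$ that decide the sentences assigned to $(i,t)$.

For (b), consider the finitely many words $\sigma$ that end in $(i,t)$, have length at most $i+1$, and have all entries of $\pi(\sigma)$ at most $i$. Assign to $(i,t)$ the sentences "$\dot z(|\sigma|)\in Z_\sigma$" for these $\sigma$. By Lemma 4.7(b) and $r(k)\ge k$, for almost all $k$ the word $z{\restriction}(k+1)$ is among those considered for the letter $z(k)$. □

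The following theorem completes the induction step.

**Theorem 5.3.** *The filter $\mathcal F_\delta$ can be chosen so that, for every closed $S$ with $\operatorname{top}(S)=\delta$ and every stem $s$ on $S$, $\mathbb P_s$ forces that $U_S$ is a selective ultrafilter.*

*Proof.* Fix $S$ and $s$. Let $\dot x$ name a subset of $\omega$ and let $\dot f$ name a member of $\omega^\omega$. Consider the following open subsets of $\mathbb Y$:
$$\mathcal D_{\dot x}:=\{y\mid\ \Vdash y[\dot r]\subseteq^*\dot x\text{ or }y[\dot r]\subseteq^*\omega\smallsetminus\dot x\},$$
$$\mathcal E_{\dot f}:=\{y\mid\ \Vdash\forall^\infty i\in y[\dot r]\ \forall j\in y[\dot r]\colon i<j\Rightarrow\dot f(i)<j\}.$$

*The set $\mathcal D_{\dot x}$ is dense.* For a word $\sigma$ with last letter $(i,t)$, let $c(\sigma)=1$ iff $t\Vdash^*i\in\dot x$. By Corollary 5.2(a), for almost all $k$ we have $c(z{\restriction}(k+1))=1$ iff $r(k)\in x$. Now apply Lemma 2.4 and Corollary 5.2(b).

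*The set $\mathcal E_{\dot f}$ is dense.* Let $D_0:=H$. For $k\ge1$, let $D_k$ be the set of words whose last letter $(i,t)$ satisfies $t\Vdash^*\dot f(\dot r(k-1))<i$. Assign to $(i,t)$ these sentences for $1\le k\le i+1$. By Corollary 5.2(a), for almost all $j$ and all $1\le k\le j$,
$$z{\restriction}j\in D_k\iff f(r(k-1))<r(j-1).$$
So $z$ has infinitely many initial segments in each $D_k$. Given $y$, take $y'\le y$ from Lemma 2.5. Since $r$ is eventually increasing, $f(r(k-1))<r(k'-1)$ for almost all pairs $k<k'$ of consecutive $y'$-stops. Thus $y'\in\mathcal E_{\dot f}$.

As $\mathbb Y$ is $\sigma$-closed, $\bigcap_n\mathcal D_{\dot x_n}$ is dense for every sequence $\langle\dot x_n\rangle$ of names. There are at most $\mu$ choices of $S$, $s$, $\langle\dot x_n\rangle$ and $\dot f$, up to equivalence of names. By (A), let $\mathcal F_\delta$ meet all the corresponding dense sets.

Then $U_S$ is an ultrafilter, and any sequence $\langle Y_i\rangle$ of its members has a pseudo-intersection $Y'\in U_S$. Choose $f$ with $Y'\smallsetminus f(i)\subseteq Y_i$, and take $y\in\mathcal F_\delta\cap\mathcal E_{\dot f}$. A final segment of $Y'\cap y[r]$ witnesses selectivity. □

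## 6. The Laver Property

**Theorem 6.1.** *Let $s$ be a stem on a closed set $S$ and let $\gamma$ be an ordinal. In $V[a{\restriction}\gamma]$, let $b$ be a sequence of non-empty finite sets, let $h$ be a width, and let $\dot x$ be a name in the quotient for a member of $\prod b$. Then there are a $\gamma$-tail $w$ and a slalom $\varphi\in\mathcal S(b,h)$ such that $w\Vdash\dot x\in\varphi$.*

*Consequently, $V[a]$ has the Laver property over $V[a{\restriction}\gamma]$.*

*Proof.* The second assertion follows from the first: given $p$ in the quotient, apply it to $s_p$ and take the meet with $p$. We prove both by induction on $\delta=\operatorname{top}(S)$, and may assume $\gamma<\delta$. Let $g:=\lfloor h^{1/4}\rfloor$, which is a width.

Suppose that $\delta=\beta+1$. By Fact 2.1(d) and mixing, some $\beta$-tail forces $\dot x\in\dot\psi$, where $\dot\psi$ names a member of $\mathcal S(b,g)\cap V[a{\restriction}\beta]$. The set $\mathcal S(b,g)$ is itself a product of finite sets. So, by induction, some $\gamma$-tail forces $\dot\psi\in\Psi$ for a slalom $\Psi\in V[a{\restriction}\gamma]$ of width $g$. Let $\varphi(k):=\bigcup\Psi(k)$, which has size at most $g(k)^2$.

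Now let $\delta$ be a limit, and fix a cofinal sequence $\gamma=\gamma_0<\gamma_1<\cdots$. In $V[a{\restriction}\gamma_n]$, let $x_n(k)$ be the unique value that some $\gamma_n$-tail forces for $\dot x(k)$. It exists by Lemma 4.6.

By induction, there is a $\varphi_n\in\mathcal S(b,g)\cap V[a{\restriction}\gamma_n]$ such that some $\gamma_n$-tail forces $\dot x_{n+1}\in\varphi_n$. Fix names for the $\varphi_n$.

Also by induction, $V[a{\restriction}\gamma_n]$ has the Laver property over $V[a{\restriction}\gamma]$. So $\varphi_n$ is pointwise contained in a slalom of width $g^2$ from $V[a{\restriction}\gamma]$. By the ccc, countably many such slaloms $\psi_j$ ($j<\omega$) suffice for all $n$ and all generics. In $V[a{\restriction}\gamma]$, define
$$\varphi(k):=\{x_0(k)\}\cup\bigcup_{j<g(k)-1}\psi_j(k).$$
Then $\varphi\in\mathcal S(b,h)$ and $x_0\in\varphi$. For each $n$, it is forced that $\varphi_n(k)\subseteq\varphi(k)$ for almost all $k$.

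In $V[a{\restriction}\gamma_n]$, choose $m\ge n$ such that $\varphi_n(k)\subseteq\varphi(k)$ for $k\ge m$. Each of the statements
$$\dot x_{n+1}\in\varphi_n,\qquad\dot x{\restriction}m=x_n{\restriction}m,\qquad\dot x{\restriction}m=\dot x_{n+1}{\restriction}m$$
is forced by a $\gamma_n$-tail; for the last one, mix $\gamma_{n+1}$-tails. Taking the meet and mixing, we obtain a $\gamma_n$-tail $w_n$ forcing
$$\dot x{\restriction}n=\dot x_n{\restriction}n\quad\text{and}\quad(\dot x_n\in\varphi\Rightarrow\dot x_{n+1}\in\varphi).$$
Hence $w:=\bigwedge_nw_n$ forces $\dot x_n\in\varphi$ for all $n$, and so it forces $\dot x\in\varphi$. □

## 7. Proving the Main Theorem

### 7.1. The whole forcing

**Definition 7.2** below describes the generic objects; we first define the poset.

**Definition 7.1.** Let $\mathbb Q$ be the set of all conditions in the sense of Definition 4.2. Let $q\le_{\mathbb Q}p$ iff

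(i) $S_q\supseteq S_p$ and $s_q{\restriction}S_p\sqsupseteq s_p$; and

(ii) in $\mathbb P_{s_q}$, $q$ forces $\dot a{\restriction}S_p\in[p]$.

By Lemma 4.8, this relation is transitive. It extends the order of each $\mathbb P_s$. The same lemma shows that a constraint for $s$ is also a constraint for any stem $s'\supseteq s$ on a larger closed set. Intersecting constraints, we get:

$(*_4)$ If $s_p\cup s_q$ is a function, then $p$ and $q$ are compatible in $\mathbb Q$.

**Definition 7.2.** For a $\mathbb Q$-generic $G$, let $a_\alpha:=\bigcup\{s_p(\alpha)\mid p\in G,\ \alpha\in S_p\}$ for $\alpha<\eta$. For closed $S$, let $V_S:=V[a{\restriction}S]$.

**Lemma 7.3.** *For each closed $S$ there is a stem $s$ on $S$ with $\mathbf 1_s\in G$. For any such $s$:*

*(a) $G\cap\mathbb P_s$ is $\mathbb P_s$-generic, with generic sequence $a{\restriction}S$.*

*(b) A condition $p$ with $S_p\subseteq S$ is in $G$ iff $s_p(\beta)=s(\beta)$ for almost all $\beta\in S_p$ and $a{\restriction}S_p\in[p]$.*

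*Proof.* By density, some $q\in G$ has $S_q\supseteq S$. Let $s:=s_q{\restriction}S$.

(a): Let $D\subseteq\mathbb P_s$ be dense and $q\le_{\mathbb Q}\mathbf 1_s$. By Lemma 4.8, some $q'\le q$ in $\mathbb P_{s_q}$ forces $\dot a{\restriction}S\in[p]$ for a particular $p\in D$. After lengthening finitely many stems, $q'\le_{\mathbb Q}p$. So $G$ meets $D$.

If two members of $\mathbb P_s$ are compatible in $\mathbb Q$, then by Lemma 4.8 some $\mathbb P_s$-generic sequence obeys both. So they are compatible in $\mathbb P_s$. This proves (a).

(b): If $p\in G$, take $q\in G$ below $p$ and $\mathbf 1_s$, and apply (a) to $s_q$. Conversely, if the two requirements hold, then (a) gives a $q\in G\cap\mathbb P_s$ that forces $\dot a{\restriction}S_p\in[p]$ and satisfies $s_q{\restriction}S_p\sqsupseteq s_p$. So $q\le_{\mathbb Q}p$. □

**Lemma 7.4.** *$\mathbb Q$ is proper and $\aleph_2$-cc. Every real in $V[G]$ belongs to $V_S$ for some closed $S$.*

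*Proof.* By CH and the $\Delta$-system lemma, among any $\aleph_2$ conditions there are two whose stems agree on their common domain. They are compatible by $(*_4)$.

Let $M$ be a countable elementary submodel of a large $H_\chi$ with $p,\mathbb Q\in M$. We build stems $s_p=s_0\subseteq s_1\subseteq\cdots$ in $M$, on closed sets whose union is $M\cap\eta$.

For a finite partial function $u$ from $\operatorname{dom}s_n$ to $[\omega]^{<\omega}$, let $s_n[u]$ be $s_n$ overwritten by $u$. By bookkeeping, we handle each pair $(D,u)$, where $D\in M$ is dense open and $u\in M$, at some step $n$ with $\operatorname{dom}u\subseteq\operatorname{dom}s_n$. If there is a $p'\in D$ with $s_{p'}\supseteq s_n[u]$, we choose one in $M$ and let $s_{n+1}$ extend $s_n$ by the values of $s_{p'}$ outside $\operatorname{dom}s_n$.

By (B), extend $\bigcup_ns_n$ to a stem $s$ on a closed set $S$. Let $q\le_{\mathbb Q}p$ have stem $s$. We show that $q$ is $(M,\mathbb Q)$-generic.

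Let $D\in M$ be dense open and let $q'\le_{\mathbb Q}q$ be in $D$. Let $u$ list the finitely many values of $s_{q'}$ on $M\cap\eta$ that differ from those of $s$. At the step $n$ for $(D,u)$ we had $s_{q'}\supseteq s_n[u]$, so some $p'\in D\cap M$ was chosen. Then $s_{p'}\subseteq s_{q'}$, and $p'$ is compatible with $q'$ by $(*_4)$.

Finally, if $q\in G$, then any real with a name in $M$ is computed from $G\cap M$. This set belongs to $V_S$ by Lemma 7.3(b). □

The poset for Theorem 1.3 is the poset of Lemma 3.2 followed by $\mathbb Q$. It is proper and $\aleph_2$-cc, so it preserves cofinalities. It has the Laver property by Lemma 7.4 and Theorem 6.1 with $\gamma=0$.

### 7.2. The Borel conjecture

Work in $V[G]$. For $\alpha<\eta$, let $f_\alpha$ be the increasing enumeration of $a_\alpha$, and let
$$R_\alpha:=\bigcup\{2^\omega\cap V_S\mid S\subseteq\alpha\text{ closed}\}.$$
Since $\operatorname{cf}(\eta)=\kappa$, any set of fewer than $\kappa$ reals is contained in some $R_\alpha$. The next argument follows those for the Laver and Mathias models [Lav76, Bau83].

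**Lemma 7.5.** *Let $\varphi\in V[G]$ satisfy $\varphi(k)\subseteq2^{f_\alpha(k)}$ and $|\varphi(k)|\le k+1$ for all $k$. Then only countably many $x\in R_\alpha$ satisfy $x{\restriction}f_\alpha(k)\in\varphi(k)$ for infinitely many $k$.*

*Proof.* Choose a closed $S\ni\alpha$ with $\varphi\in V_S$. Let $N:=V_{S\cap\alpha}$ and $U:=U_{S\cap\alpha}$. By Theorem 6.1, $\varphi$ is pointwise contained in a slalom of width $(k+1)^2$ from $N[a_\alpha]$. So $N$ contains a sequence of $\mathbb M(U)$-names $\dot x_{k,j}$ ($j<(k+1)^2$) for members of $2^\omega$ such that
$$\varphi(k)\subseteq\{x_{k,j}{\restriction}f_\alpha(k)\mid j<(k+1)^2\}.$$

In $N$, use Fact 2.1(a) to choose, for each finite $v$, reals $x^v_j$ ($j<(|v|+1)^2$) and sets $X_{v,m}\in U$ such that
$$(v,X_{v,m})\Vdash\dot x_{|v|,j}{\restriction}m=x^v_j{\restriction}m\quad\text{for all }j .$$

Let $x\in R_\alpha$ differ from the countably many reals $x^v_j$. Take a closed $S'$ with $S\cap\alpha\subseteq S'\subseteq\alpha$ and $x\in V_{S'}$. In $V_{S'}$, choose $m(v)$ such that $x{\restriction}m(v)\ne x^v_j{\restriction}m(v)$ for all $j$, and put
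$$Y_v:=X_{v,m(v)}\smallsetminus m(v)\in U\subseteq U_{S'}.$$

The real $a_\alpha$ is $\mathbb M(U_{S'})$-generic over $V_{S'}$. By Fact 2.1(c), for almost all $k$, the set $v$ of the first $k$ elements of $a_\alpha$ satisfies $a_\alpha\smallsetminus v\subseteq Y_v$. For such $k$ we have $f_\alpha(k)\ge m(v)$, and $x_{k,j}{\restriction}m(v)\ne x{\restriction}m(v)$ for all $j$. So $x{\restriction}f_\alpha(k)\notin\varphi(k)$. □

**Corollary 7.6.** *Every member of $\mathcal I_{f_\alpha}$ has countable intersection with $R_\alpha$. Hence the Borel conjecture holds in $V[G]$.*

*Proof.* If $|\sigma(k)|\ge f_\alpha(k)$ for almost all $k$, apply Lemma 7.5 with $\varphi(k):=\{\sigma(k){\restriction}f_\alpha(k)\}$ for these $k$. As $\kappa\ge\aleph_2$, every uncountable set of reals has uncountable intersection with some $R_\alpha$. So it does not have strong measure zero. □

This proves (II) of Theorem 1.3.

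### 7.3. The values of the cardinal characteristics

*Proof of (I).* There are $\mu$ closed sets, and each $V_S$ has $\aleph_1$ reals by Fact 4.4(c). So $\mathfrak c\le\mu$.

For every closed $S\subseteq\alpha$, the real $a_\alpha$ is $\mathbb M(U_S)$-generic over $V_S$. Hence $f_\alpha$ dominates $V_S$, and no set in $V_S$ splits $a_\alpha$. It follows that the $a_\alpha$ are distinct, so $\mathfrak c=\mu$. It also follows that $\mathfrak b,\mathfrak s\ge\kappa$, and that a cofinal subset of $\eta$ indexes a dominating family.

For $\beta<\alpha$ we have $a_\beta\in U_{\{\beta\}}$, so $a_\alpha\subseteq^*a_\beta$. A cofinal subset of $\eta$ therefore also indexes a base of an ultrafilter. Thus $\mathfrak d,\mathfrak u\le\kappa$, and the ZFC inequalities $\mathfrak b,\mathfrak s\le\mathfrak d$ and $\mathfrak b\le\mathfrak u$ give (I). □

*Proof of (III).* By the Laver property, the $\aleph_1$ slaloms of $V$ witness $\mathfrak c^\forall_{b,h}\le\aleph_1$, and there are no Cohen or random reals over $V$.

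Next, suppose that $\varphi\in\mathcal S(b,h)$ catches all of $\prod b\cap V$ in the sense of $\in^*$. We use the stems on new coordinates to find a witness for $\mathfrak v^\forall_{b,h}\le\aleph_1$ regardless of whether such a $\varphi$ exists. Identify $b(n)$ with $|b(n)|$, and for $\xi<\omega_1$ let
$$x_\xi(n):=\min(a_{\omega\cdot\xi+n})\bmod|b(n)|.$$
By density, these reals list $\prod b\cap V$, so it remains to exclude $\varphi$.

Take a closed $S$ and a stem $s$ with $\mathbf 1_s\in G$ and $\varphi\in V_S$. For each of the countably many $t\sqsupseteq s$, let $\varphi_t\in\mathcal S(b,h)\cap V$ be defined by $t\Vdash^*\dot\varphi(n)=\varphi_t(n)$. In $V$, choose $x\in\prod b$ with $x\notin^*\varphi_t$ for every $t$. A condition with stem $t$ that forces $x(n)\in\dot\varphi(n)$ for all $n\ge m$ would give $x\in^*\varphi_t$. So $x\notin^*\varphi$, a contradiction.

All four cardinals are uncountable in ZFC, which proves (III). □

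*Proof of (IV).* Fix $\lambda$ as in (IV), and let $f:=f_\lambda$ and $h(n):=n+1$. There are $\lambda$ closed subsets of $\lambda+1$, so the corresponding models $V_S$ contain $\lambda$ reals altogether. Also $|R_\lambda|=\lambda$.

Let $b'\in V[a_\lambda]$ and $x\in\prod b'$. Choose a closed $S\ni\lambda$ with $x\in V_S$. By Theorem 6.1, $x$ is caught by a slalom of width $h$ from $V_{S\cap(\lambda+1)}$. Hence:

$(*_5)$ $\mathfrak c^\forall_{b',h}\le\lambda$ for every $b'\in V[a_\lambda]$.

By Lemma 7.5, $\lambda$ slaloms are needed to catch the sequences $\langle x{\restriction}f(k)\mid k<\omega\rangle$, for $x\in R_\lambda$, infinitely often. So $\lambda\le\mathfrak c^\exists_{b,h}\le\mathfrak c^\forall_{b,h}\le\lambda$.

By Corollary 7.6, $\operatorname{cov}(\mathcal I_f)\ge\lambda$. For the converse, we use the connection between Yorioka ideals and slaloms from [KO14, KM22]. Partition $\omega$ into consecutive intervals $J_n$ of length $n+1$. Let $l(n):=\max\{f(k^k)\mid k\in J_n\}$ and $b'(n):=2^{l(n)}$.

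Given $\varphi\in\mathcal S(b',h)$, choose $\sigma$ so that $\langle\sigma(k)\mid k\in J_n\rangle$ consists of strings of length $l(n)$ and includes all members of $\varphi(n)$. Then $[\sigma]_\infty\in\mathcal I_f$, and this set contains every $x$ with $\langle x{\restriction}l(n)\mid n<\omega\rangle\in^*\varphi$. By $(*_5)$, $\operatorname{cov}(\mathcal I_f)\le\lambda$. □

This concludes the proof of Theorem 1.3. The Main Theorem is the case $\mu=\kappa^{\aleph_0}$.

## 8. Discussion

Suppose that GCH holds in the ground model. Taking $\mu=\kappa$ gives the Borel conjecture with $\mathfrak b=\mathfrak c=\kappa$, for any regular $\kappa\ge\aleph_2$. Taking $\mu=\aleph_\mu$ of uncountable cofinality gives continuum many different cardinals of each of the types $\mathfrak c^\forall_{b,h}$, $\mathfrak c^\exists_{b,h}$ and $\operatorname{cov}(\mathcal I_f)$. In contrast to [CKM21], these coexist with the Borel conjecture and a large $\mathfrak b$.

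The construction keeps two kinds of choices apart. A choice between incompatible alternatives at infinitely many coordinates is always made by a stem in the ground model. A choice that depends on earlier generics only ever shrinks a set in an ultrafilter. This gives $(*_4)$, and it is why the continuum is not collapsed as it would be in a long countable support iteration.

Our indices are well-ordered and the generics form a tower. So our models contain both a scale and a selective ultrafilter, and they do not answer the following questions.

**Question 8.1.** *Is the Borel conjecture consistent with $\mathfrak b<\mathfrak d$?*

**Question 8.2.** *Is it consistent that $\mathfrak b>\aleph_2$ and there are no rapid ultrafilters?*

By (IV), some localisation cardinals with new parameters are large in our models.

**Question 8.3.** *Is it consistent that $\mathfrak d>\aleph_2$ and $\mathfrak c^\forall_{b,h}\le\aleph_1$ for all $b$ and all widths $h$?*
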